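\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\framed}[3]{\par\bigskip\noindent\fbox{\parbox{0.97\textwidth}{%
  \begin{#1}\label{#2}\rm #3\end{#1}}}\par\bigskip}
\newenvironment{proof}{\par\noindent{\bf Proof.} }{\hfill$\Box$\par\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\ang}[1]{\langle #1\rangle}

\title{Worst-case evaluation complexity and optimality of regularization methods
for nonconvex smooth optimization in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of evaluations needed to find a point with gradient norm at
most $\epsilon$ for a nonconvex function of $n$ variables whose Hessian is
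$\alpha$-H\"older continuous. Cartis, Gould and Toint proved a lower bound of
order $\epsilon^{-\chi}$, where $\chi=(2+\alpha)/(1+\alpha)$, for a class of
Newton-like methods. For arbitrary methods, such a bound has so far required $n$
to grow polynomially with $1/\epsilon$. We prove it for all deterministic and
randomized methods, using function values and derivatives of any order, in every
fixed dimension $n>3\chi$. Hence cubic regularization is optimal for $n\geq5$
and steepest descent for $n\geq7$, which answers a question of Chewi, Bubeck and
Salim. For $4\leq n\leq3\chi$, the same example gives the lower bound
$\epsilon^{-n/3+o(1)}$. We also describe a randomized method needing
$\calO(\epsilon^{-n/2})$ evaluations, so that the order $\epsilon^{-\chi}$ is not
optimal when $n<2\chi$. The results hold for every order of smoothness.
\end{abstract}

\section{Introduction}

Regularized forms of Newton's method are the reference point in the worst-case
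analysis of smooth nonconvex minimization. If the Hessian of $f$ is
$\alpha$-H\"older continuous, a regularization of power $2+\alpha$ finds a point
with $\|\nabla f\|\leq\epsilon$ in $\calO(\epsilon^{-\chi})$ evaluations, where
$\chi=(2+\alpha)/(1+\alpha)$ \cite{NP,CGT11,CGT17}. The two ends of this range
are the order $\epsilon^{-3/2}$ of cubic regularization and the order
$\epsilon^{-2}$ of steepest descent \cite{Nes}.

Our subject is whether \emph{any} method can do better on problems with a given
number $n$ of variables. Two kinds of matching lower bounds are known. Cartis,
Gould and Toint \cite[Theorem~3.2]{CGT17} need only one variable, but restrict
the method to a class $\mathcal{M}.\alpha$ of perturbed Newton iterations.
Carmon, Duchi, Hinder and Sidford \cite{CDHS}, who consider Lipschitz continuous
derivatives of any order, allow every method. However, they need $n$ of order
$\epsilon^{-\chi}$ for deterministic methods and
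$\epsilon^{-2\chi}\log(1/\epsilon)$ for randomized ones.

Much less is known about arbitrary methods when $n$ is fixed. Bisection solves
univariate problems in $\calO(\log(1/\epsilon))$ evaluations \cite{CBS}. The
trapping methods of Hollender and Zampetakis \cite{HZ} and of Zhou, Sugiyama and
Suzuki \cite{ZSS} need $\calO(\epsilon^{-(n-1)})$, and this is sharp for
deterministic methods when $n=2$ \cite{HZ,Kon}. To our knowledge,
$\epsilon^{-1}$ is the best lower bound available in any fixed dimension for
methods that use function values.\footnote{If function values are withheld, the
order $\epsilon^{-\chi}$ holds for deterministic methods when $n=1$
\cite{CBS,ZS}.} It has been argued that a growing dimension is unavoidable
\cite[Section~1.2]{CDHS}, because the grid search of Vavasis \cite{Vav} beats
steepest descent for every $n$. That search, however, relies on a bounded domain.
Chewi, Bubeck and Salim \cite{CBS} ask whether a lower bound of order
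$\epsilon^{-2}$ holds for randomized methods with $n=\calO(\log(1/\epsilon))$,
and the case of fixed $n\geq3$ is posed as an open problem in \cite{HZ}.

We show that neither a restriction on the method nor a growing dimension is
needed: the lower bound of order $\epsilon^{-\chi}$ holds for all methods as soon
as $n>3\chi$. Seven variables therefore suffice for every $\alpha\in[0,1]$, and
five for $\alpha=1$. In view of the bivariate case, one would hope for the same
statement for every $n\geq3$. We show that this is false, by means of a
randomized method of complexity $\calO(\epsilon^{-n/2})$. The dimensions
$2\chi\leq n\leq3\chi$ remain undecided.

Hiding a minimizer at the end of a path is an idea of Aldous \cite{Ald} and
Vavasis \cite{Vav}, and random paths are used for this purpose in
\cite{Aar,BM}. Our comparison of a run with runs on truncated objectives adapts
arguments of \cite{WS,CDHS}. The new ingredient is a hierarchy of nested basins
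which prevents a method from following the path with long steps.

Section~2 specifies the methods and objectives. The example is constructed and
analysed in Section~3, and its consequences for optimality are drawn in
Section~4. Section~5 presents the faster method for low dimensions, and
Section~6 lists what is left open.

{\bf Notation.} We write $\|\cdot\|$ for the Euclidean norm and the induced norm
on tensors, and $t_+=\max(t,0)$. The letters $C$ and $c$ denote positive
constants which may change from line to line. They may depend on $n$ and on the
exponents and orders of derivatives involved, but not on $\epsilon$, on the
method, or on the size $T$ and level $k$ introduced below.

\section{The classes of methods and objectives}

A \emph{method} chooses points $y_1,y_2,\ldots\in\R^n$. Each $y_i$ is a
measurable function of a random seed and of the values of $f$ and of all its
derivatives at $y_1,\ldots,y_{i-1}$. Each point, including the one returned,
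counts as one evaluation, and other computations are free. We call $y$
\emph{$\epsilon$-critical} if $\|\nabla f(y)\|\leq\epsilon$.

Given $q>1$, write $q=p+\nu$ with $p$ an integer and $\nu\in(0,1]$, and set
\[
[f]_q=\sup_{y\neq y'}\frac{\|\nabla^pf(y)-\nabla^pf(y')\|}{\|y-y'\|^{\nu}},
\qquad \chi=\frac{q}{q-1}.
\]
We consider objectives satisfying the following assumption.
\begin{description}
\item[\fbox{F.$q$}] The function $f:\R^n\to\R$ is $p$ times continuously
differentiable, $f(0)-\inf f\leq1$ and $[f]_q\leq1$. If $q>2$, then also
$[f]_2\leq1$.
\end{description}
Second-order methods correspond to $q=2+\alpha$. A $C^\infty$ function
satisfying F.$(2+\alpha)$ has a Lipschitz continuous gradient and an
$\alpha$-H\"older continuous Hessian. It therefore satisfies assumption
A.$\alpha$ of \cite{CGT17}, with constants independent of $\epsilon$.

\section{An example of inefficient behaviour for all methods}

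We build a function whose critical points lie at the end of a long descending
valley. Smoothness forces a valley of depth $D$ to have width about $D^{1/q}$ or
more, and a method can follow it with steps of that length. We therefore lead the
valley through wide basins with low floors. In a basin the valley is shallow
again, so the construction can be repeated at a smaller scale. A basin meant to
cost $L$ evaluations must be hard to find, must hide the smaller basins within
it, and must hide its own outlet. Each of the three requirements uses up a factor
$L$ in volume, which explains the condition $n>3\chi$.

\subsection{Scales}

Let $m=n-1\geq3$, write $y=(x,z)\in\R^m\times\R$, and fix
$0<\beta<1-3/n=(m-2)/(m+1)$. For $\theta>1$, put
\[
a=\frac1\theta+\frac1m\Big(1-\frac1\theta\Big),\qquad b=\theta\beta,\qquad
d=\frac{m^2+1}{m(m+1)}.
\]
We choose $\theta$ so that $b<a<d<1$ and
\begin{equation}\label{expo}
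m(1-a)>1,\qquad m(1-d)>b,\qquad m(d-b)>1,\qquad (m-1)a+b-m\beta>1.
\end{equation}
To see that this is possible, first take $\theta=(m-1)/(m-2)$. Then
$a=(m-1)/m$ and $b<(m-1)/(m+1)$, so $b<a<d<1$. The second and third conditions
in (\ref{expo}) hold, since they are equalities for $b=(m-1)/(m+1)$. The
left-hand side of the fourth decreases with $\beta$, and equals
$1+(m^2-3m+1)/(m^2+m)>1$ for $\beta=(m-2)/(m+1)$. The first is an equality, and
a slight increase of $\theta$ makes it strict.

Let $\eta>0$ be small, $L_*$ large, and $T\geq L_*^\theta$. Define
$L_k=T^{\theta^{k-K}}$, where $K\geq1$ is the integer for which
$L_*\leq L_0<L_*^\theta$. Thus $L_K=T$ and $L_{k+1}=L_k^\theta$. We set
$\ell_k=L_k^{1-\eta}$ and $\omega_k=L_k^b=L_{k+1}^\beta$ and, for $k\geq1$,
\[
w_k=L_k^{b+\eta},\quad \rho_k=L_k^d,\quad J_k=\lceil L_k/L_{k-1}\rceil,\quad
M_k=\lceil J_k^{1/m}\rceil,\quad W_k=10mM_k\ell_{k-1}.
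\]
Then $W_k$ is of order $L_k^{a-\eta/\theta}$. By (\ref{expo}), we may fix $\eta$
so small that
\begin{equation}\label{pi}
\pi_k:=\Big(\frac{W_k}{\ell_k}\Big)^m+\frac{\rho_k^mw_k}{\ell_k^{m+1}}
+\Big(\frac{\omega_k}{\rho_k}\Big)^m+\frac{\omega_{k-1}^m}{w_kW_k^{m-1}}
\leq CL_k^{-1-\eta}
\end{equation}
and that each term in
\begin{equation}\label{order}
\omega_{k-1}\ll\omega_k\ll w_k\ll W_k\ll\rho_k\ll\ell_k\ll L_k
\end{equation}
exceeds the previous one by a positive power of $L_k$. We take $L_*$ so large
that these ratios, as well as $\ell_0/\omega_0$, are at least $100m$, and use
this below without further mention. Finally, let
\[
\Lambda_0=L_0,\qquad \Lambda_k=J_k\Lambda_{k-1}+5\ell_k,\qquad N_k=J_1\cdots J_k
\quad(N_0=1).
\]
We have $\Lambda_k/L_k\leq(1+L_k^{1/\theta-1})\Lambda_{k-1}/L_{k-1}+5L_k^{-\eta}$,
and the $L_k$ grow doubly exponentially. Hence, for $L_*$ large enough,
\begin{equation}\label{sizes}
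L_k\leq\Lambda_k\leq2L_k \quad\mbox{and}\quad L_k/L_0\leq N_k\leq2L_k .
\end{equation}
One more lower bound on $L_*$ is imposed in (\ref{steep}). The choice of $L_*$
depends only on $n$ and $\beta$.

We use the $C^\infty$ step function $S$ which equals $1$ for $t\leq0$, $0$ for
$t\geq1$, and $\big(1+\exp(\frac1{1-t}-\frac1t)\big)^{-1}$ in between. On $(0,1)$
one has $-S'=S(1-S)(t^{-2}+(1-t)^{-2})$. Therefore, for every $\delta\in(0,1)$,
\begin{equation}\label{step}
8S(1-S)\leq|S'|\leq C_\delta(1-S)^{1-\delta}.
\end{equation}
The ramp $\Phi_\omega(t)=\int_{-\infty}^t(1-S(u/\omega))\,du$ is convex, vanishes
for $t\leq0$, equals $t-\omega/2$ for $t\geq\omega$, and satisfies
$t_+-\omega/2\leq\Phi_\omega(t)\leq t_+$.

\subsection{Blocks}

A \emph{block} $B$ of level $k$ occupies a slab $z_B\leq z\leq z_B+\Lambda_k$. It
is given an entry point $P\in\R^m$ and an exit point $P'\in\R^m$ with
$\|P'-P\|\leq2m\ell_k$. It specifies a curve $\gamma(z)$ from $P$ to $P'$ and a
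width $\omega(z)$. Its part of the \emph{valley} is the set of points of the slab
with $\|x-\gamma(z)\|\leq2\omega(z)$. We describe a block in its own coordinates,
that is, after a translation making $z_B=0$ and $P=0$.

A block of level $0$ is called a \emph{cell}. It has
$\gamma(z)=(1-S(z/L_0))P'$ and $\omega(z)=\omega_0$.

Now let $k\geq1$, and drop the index $k$ from $\ell,w,\rho,J,M$ and $W$. The
block draws the independent, uniformly distributed variables
\[
z_0\in[\ell,2\ell],\quad V\in[w,2w],\quad R\in[\rho,2\rho],\quad
\xi_j\in\{0,1\}^m,\quad U_j\in[0,1]^m\quad(1\leq j\leq J).
\]
Variables of different blocks are independent. Let $Z_j$ be obtained from
$\xi_1+\cdots+\xi_j$ by replacing each coordinate with its distance to
$2M\mathbb{Z}$, and put
\[
X_0=0,\quad X_j=\ell_{k-1}(Z_j+U_j),\quad Y=X_J,\quad \hat Y=Y/\|Y\|,\quad
z_1=z_0+2W+J\Lambda_{k-1}.
\]
Then $\|X_j-X_{j-1}\|\leq2m\ell_{k-1}$ and $\|X_j\|\leq W/5$. The block's part of
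the valley has three pieces.
\begin{description}
\item[Head] ($0\leq z\leq z_0+2W$). Here $\gamma=0$ and
$\omega(z)=\omega_{k-1}+(\omega_k-\omega_{k-1})S((z-z_0-W)/W)$.
\item[Body] ($z_0+2W\leq z\leq z_1$). This is given by $J$ consecutive sub-blocks
of level $k-1$. The $j$-th has entry point $X_{j-1}$ and exit point $X_j$.
\item[Tail] ($z_1\leq z\leq\Lambda_k$). With $u=z-z_1$, we set
\begin{align*}
\varrho(z)&=\|Y\|+\Phi_{\omega_{k-1}}(u-V-\|Y\|)-\Phi_{\omega_{k-1}}(u-V-R),\\
\gamma(z)&=\mu(z)\varrho(z)\hat Y+(1-\mu(z))P',\qquad
\mu(z)=S((z-\Lambda_k+2\ell)/\ell),\\
\omega(z)&=\omega_k-(\omega_k-\omega_{k-1})S((u-R-3w)/w).
\end{align*}
\end{description}
In the tail, $\mu=1$ for $u\leq4\rho$, and
\begin{equation}\label{median}
|\varrho(z)-\bar\varrho(z)|\leq\omega_{k-1}/2,\quad\mbox{where $\bar\varrho(z)$
is the median of $\|Y\|$, $u-V$ and $R$.}
\end{equation}
So the valley moves outwards along a cone to $R\hat Y$, widens, and later moves
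to $P'$. The pieces join in a $C^\infty$ manner, and $\|\gamma'\|+|\omega'|\leq C$.

A block of level $k\geq1$ also has a \emph{basin}. With
$\ang{x}=(\|x\|^2+\omega_k^2)^{1/2}$ and
\[
r(z)=z-z_0-\Phi_{\omega_k}(z-z_0-W)+\Phi_{\omega_k}(z-z_1-W),
\]
the basin is the closed support of
\begin{equation}\label{Xi}
\Xi_B(x,z)=S\Big(\frac{\ang{x}-r(z)}{\omega_k}\Big)\,
S\Big(\frac{u-\ang{x}-5w}{w}\Big)\,S\Big(\frac{u-3\rho}{w}\Big).
\end{equation}
It is a tube of radius about $W$, ending in a thin conical shell of radius about
$3\rho$. Of the variables drawn by $B$, it depends on $z_0$ only. Note that
$0\leq r'\leq1$, that $r=z-z_0$ for $z\leq z_0+W$, and that
\begin{equation}\label{rbounds}
u\leq r(z)\leq\max(W,u)+\omega_k/2 .
\end{equation}

\framed{lemma}{geom}{Let $B$ be a block of level $k\geq1$, in its own
coordinates.
\begin{enumerate}
\item Its basin and its part of the valley satisfy $\|x\|\leq3m\ell$, and its
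basin satisfies $z_0\leq z\leq\Lambda_k-2\ell$. The body and the basins of the
sub-blocks lie in the interior of $\{\Xi_B=1\}$.
\item The basin, head and body lie in
$\{\|x\|\leq2W\}\cup\{\|x\|\leq4\rho,\ |u-\|x\||\leq7w\}$.
\item Near any point of the head or tail, one of the following holds.

\emph{Entrance:} $\gamma=0$, $\omega=\omega_k$ and
$\Xi_B=S((\ang{x}-z+z_0)/\omega_k)$.

\emph{Floor:} $\Xi_B=1$.

\emph{Outlet:} $\gamma=R\hat Y$, $\omega=\omega_k$, $z\geq z_0$ and
$\Xi_B=S((u-\ang{x}-5w)/w)$.

\emph{Exterior:} $\varrho=R$, $\omega=\omega_k$ and $\Xi_B=0$.
\end{enumerate}}

\begin{proof}
If $\Xi_B>0$, then $\ang{x}<r+\omega_k$, $u<\ang{x}+6w$ and $u<3\rho+w$. The
first inequality forces $z>z_0$. With (\ref{rbounds}), the three give the claims
on the basin in parts 1 and 2. The valley of a cell stays within $3m\ell_0$ of its
entry point. By induction, the sub-blocks therefore satisfy
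$\|x\|\leq W/5+3m\ell_{k-1}\leq W/2$. In their slabs $r\geq W$ and $u\leq0$, so all
three factors in (\ref{Xi}) equal $1$ nearby. The bounds on the head and tail are
immediate.

The head is in the entrance situation for $z\leq z_0+W/2$. It is on the floor
afterwards, since $\ang{x}\leq3\omega_k<r$. In the tail, for $u\leq R+7w$,
(\ref{median}) gives $|\ang{x}-\bar\varrho|\leq4\omega_k$. As
$\bar\varrho\leq\max(W/5,u-w)$ and $r\geq\max(W,u)$, the first factor in
(\ref{Xi}) equals $1$ nearby, and so does the third. If $u\leq R+\frac92w$, then
$u-\bar\varrho\leq\max(V,u-R)\leq\frac92w$, so the second factor also equals $1$
and the point is on the floor. For larger $u$ we have $\varrho=R$ and
$\omega=\omega_k$, which gives the outlet situation up to $u=R+7w$. Beyond that
value, the second factor vanishes if $u\leq4\rho$, and the third otherwise.
\end{proof}

\subsection{The objective function}

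Take one block of level $K$, the \emph{root}, with $z_B=0$, $P=0$ and $P'$ drawn
independently and uniformly from $[0,\ell_K]^m$. Extend $\gamma$ and $\omega$ by
constants outside its slab. We add the resulting piece with $z\leq0$ to the
valley, and count it as part of the root's entrance. Put $D_B=0$ for the root and
$D_B=2(z_B-z_{B^+})$ for any other block, where $B^+$ is the parent of $B$. For
such a block of level $k$,
\begin{equation}\label{depth}
2\ell_{k+1}\leq D_B\leq4L_{k+1}.
\end{equation}
With $\ang{x}$ as in the root, and summing over all blocks of positive level, we
define
\begin{gather}
h_0=2z+2\Phi_{\omega_K}(\ang{x}-z),\qquad h=h_0-\sum_BD_B\Xi_B,\qquad
\phi=S\Big(\frac{\|x-\gamma(z)\|}{\omega(z)}-1\Big)
S\Big(\frac{z-\Lambda_K}{\ell_K}+1\Big),\nonumber\\
f=-z+(1-\phi)h.\label{fdef}
\end{gather}
This function is $C^\infty$. The bottom of the valley has value $-z$, and $h$ is
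the height of the surrounding landscape above it.

On the root's basin, and on its valley beyond the entrance, we have
$\ang{x}<z$ and hence $h_0=2z$. Lemma~\ref{geom} and induction then show that
\begin{equation}\label{hloc}
h=2(z-z_B)+D_B(1-\Xi_B)
\end{equation}
near every point of the basin, head or tail of a block $B$ that is not in the
basin of a sub-block. The only exception is the root's entrance, where $h=h_0$.
In a cell, $h=2(z-z_{B^+})$. Now $h_0\geq\omega_K$ and $h_0\geq2z$ everywhere,
and $z-z_B\geq\ell_k$ in a basin of level $k$. With (\ref{depth}), it follows that
$h\geq0$ everywhere and that $h\geq\omega(z)$ in the valley. Since
$f=h_0-z\geq0$ for $z>\Lambda_K$, we also obtain
\begin{equation}\label{gap}
f(0)=0\quad\mbox{and}\quad f\geq-\Lambda_K\geq-2T.
\end{equation}

\framed{lemma}{grad}{There is a constant $c_0>0$ such that
$\|\nabla f\|\geq c_0$ everywhere, except possibly in the part of the valley where
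$z\geq\Lambda_K-\ell_K$.}

\begin{proof}
If $\phi=1$, then $\nabla f=(0,-1)$. If $\phi=0$, then $\nabla f=\nabla(h-z)$, and
it suffices to show that
\begin{equation}\label{cone}
\partial_zh\geq2-\sqrt2\,\|\nabla_xh\| .
\end{equation}
Suppose that the point lies in a basin other than the root's, and let $B$ be the
block of lowest level $k$ whose basin contains it. We use (\ref{hloc}) and the
coordinates of $B$. The last two factors in (\ref{Xi}) are nonincreasing in $z$.
Hence $\partial_zh\geq2$ unless the first factor lies in $(0,1)$. In that case
$\ang{x}>r\geq u$, so the second factor equals $1$ nearby. Moreover
$\|x\|\geq\omega_k$, since otherwise $r<\sqrt2\,\omega_k$, whence $z\leq z_0+W$ and
$\phi=1$. Thus $\|\nabla\ang{x}\|\geq1/\sqrt2$, and (\ref{cone}) follows from
$r'\leq1$. At all other points $h=h_0$ nearby, and the same argument applies to
the function $\Phi_{\omega_K}(\ang{x}-z)$.

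It remains to consider $0<\phi<1$ and $z<\Lambda_K-\ell_K$. Then
$\omega<\|x-\gamma\|<2\omega$. With $e=(x-\gamma)/\|x-\gamma\|$, we have
\[
\nabla_xf=(1-\phi)\nabla_xh+se,\qquad
\partial_zf=-1+(1-\phi)\partial_zh
-s\Big(e^T\gamma'+\frac{\|x-\gamma\|}{\omega}\,\omega'\Big),
\]
where, by (\ref{step}),
\begin{equation}\label{slope}
s=\frac h\omega\Big|S'\Big(\frac{\|x-\gamma\|}{\omega}-1\Big)\Big|
\geq8\phi(1-\phi)\frac h\omega .
\end{equation}

Assume first that the point is not at an outlet. Then $\nabla_xh=ge$ and
$|\partial_zh-2|\leq\sqrt2\,g$ for some $g\geq0$. Indeed, this holds with $g=0$ in
cells, on floors and in exteriors. At an entrance, including the root's, $h-2z$
is a nondecreasing function of $\ang{x}-z$ in the block's coordinates, and
$\|x\|>\omega_k$. Consequently $\|\nabla_xf\|=(1-\phi)g+s$ and
$|\partial_zf-(1-2\phi)|\leq C\|\nabla_xf\|$. Using $h\geq\omega$, we get
\[
|1-2\phi|\leq C\|\nabla f\|\quad\mbox{and}\quad 8\phi(1-\phi)\leq\|\nabla f\|.
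\]
As $(1-2\phi)^2+4\phi(1-\phi)=1$, this gives $\|\nabla f\|\geq c$.

At an outlet of level $k$, we have $\gamma'=0$, $\omega'=0$,
$\partial_zh=2+D_B|S'|/w_k$ and $\|\nabla_xh\|\leq\partial_zh$, where $S'$ is taken
at the argument of the second factor in (\ref{Xi}). Now
$h\geq2\ell_k+D_B(1-S)$. Thus (\ref{step}) with $\delta=\eta/(2\theta)$ and
(\ref{depth}) yield $D_B|S'|\leq CL_k^{\eta/2}h$, with $C$ independent of $L_*$.
For $L_*$ large enough, therefore,
\begin{equation}\label{steep}
\partial_zh\leq2+CL_k^{-\eta/2}h/\omega_k\leq h/\omega_k .
\end{equation}
If $|\partial_zf|\leq\frac12$, then $\frac12\leq(1-\phi)\partial_zh\leq\frac32$, and
so $\phi\geq\frac14$. By (\ref{slope}) and (\ref{steep}),
$s\geq2(1-\phi)\partial_zh$. Hence
$\|\nabla_xf\|\geq(1-\phi)\partial_zh\geq\frac12$.
\end{proof}

\framed{lemma}{smooth}{For every $q>1$, we have $[f]_q\leq C\max(1,T^{1-q\beta})$.}

\begin{proof}
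We claim that for every $y$ there is an index $k\in\{0,\ldots,K-1\}$ such that
\begin{equation}\label{derivs}
\|\nabla^jf(y)\|\leq C_jL_{k+1}\omega_k^{-j}\quad\mbox{for all }j\geq1.
\end{equation}
For a block of level $k$ we have $\nabla^j\Xi_B=\calO(\omega_k^{-j})$, and
$\nabla^jh_0=\calO(\omega_K^{1-j})$. Outside the valley, (\ref{derivs}) thus
follows from (\ref{hloc}) and (\ref{depth}), with the index $K-1$ where $h=h_0$.

In the valley we apply Leibniz's rule to (\ref{fdef}). If $\omega(z)\geq\lambda$
and the $j$-th derivatives of $\gamma$ and $\omega$ are $\calO(\lambda^{1-j})$ for
all $j\geq1$, then $\nabla^j\phi=\calO(\lambda^{-j})$. On a floor of level $k+1$,
and in a cell if $k=0$, this applies with $\lambda=\omega_k$. There
$h\leq4L_{k+1}$ and $\nabla h=(0,2)$, which gives (\ref{derivs}). In the other
three situations for a block of level $k$, it also applies with
$\lambda=\omega_k$, and $\nabla^jh=\calO(L_{k+1}\omega_k^{-j})$ for $j\geq0$. For
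the root, $L_{K+1}$ can be replaced by $L_K$ in this bound, so the index $K-1$
serves. The claim is proved.

Let $g$ be a partial derivative of $f$ of order $p$, and put
$A=C\max_{0\leq k<K}L_{k+1}\omega_k^{-q}$. By (\ref{derivs}), at each point
there is a $\lambda>0$ with $|g|\leq A\lambda^\nu$ and
$\|\nabla g\|\leq A\lambda^{\nu-1}$. Hence ${\rm sign}(g)|g|^{1/\nu}$ has a
gradient bounded by $A^{1/\nu}/\nu$. It follows that $g$ is $\nu$-H\"older
continuous with constant $CA$. Finally,
$L_{k+1}\omega_k^{-q}=L_{k+1}^{1-q\beta}$ and $1\leq L_{k+1}\leq T$.
\end{proof}

\subsection{The progress of an arbitrary method}

Number the $N=N_K$ cells in order of increasing $z$, and let cell $\tau$ begin at
$z=\zeta_\tau$. Let $\calR_\tau$ be the closed set consisting of the part of the
valley with $z\geq\zeta_\tau$ and of the basins of the blocks with
$z_B>\zeta_\tau$. These sets decrease with $\tau$. The \emph{rank} of a point is
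\[
\iota(y)=\max\{\tau:y\in\calR_\tau\},\quad\mbox{with $\iota(y)=0$ if
$y\notin\calR_1$.}
\]
By Lemma~\ref{grad}, every point with $\|\nabla f\|<c_0$ has rank $N$.

Let $B_0,\ldots,B_K$ be the blocks containing cell $\tau$, with $B_{k-1}$ the
$i_k$-th sub-block of $B_k$. Let $\calG_\tau$ be the $\sigma$-field generated by
all variables of the blocks that end by $\zeta_\tau$, together with the variables
$z_0$ and $(\xi_j,U_j)_{j<i_k}$ of each $B_k$, $k\geq1$. It determines the valley
up to $\zeta_\tau$ and the basins with $z_B<\zeta_\tau$.

\framed{lemma}{hit}{For every $\tau$ and every fixed $y\in\R^n$, we have
$\mathbb{E}[(\iota(y)-\tau)_+\mid\calG_\tau]\leq C$.}

\begin{proof}
We begin with two estimates for a single block of level $k\geq1$, in its own
coordinates. The binomial law with $j$ trials is unimodal with maximum at most
$j^{-1/2}$. It therefore gives mass at most $2j^{-1/2}+1/(2M)$ to any residue
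class modulo $2M$. As $m\geq2$ and $M^m\geq J$, we obtain for $j\geq1$ and
$i+j\leq J$ that
\begin{equation}\label{walk}
\max_Z\,\mathbb{P}(Z_{i+j}=Z\mid\xi_1,\ldots,\xi_i)\leq C(j^{-1/2}+M^{-1})^m
\leq C/j .
\end{equation}
In particular, $X_{i+j}$ has conditional density at most $C(J/j)W^{-m}$.

Next, suppose that $z_0$ is given, that $Y,V,R,P'$ are independent, and that $V$
and $R$ have their original laws. Suppose also that $Y$ and $P'$ have densities at
most $\lambda W^{-m}$ and $\ell^{-m}$, where $\lambda\geq1$. We claim that
\begin{equation}\label{tail}
\mathbb{P}(y\mbox{ lies in the tail})\leq C\lambda\pi_k .
\end{equation}
If $y=(x,z)$ lies in the tail, there are three cases, according to the median in
(\ref{median}). In the first two, $\mu=1$ and $\omega(z)=\omega_{k-1}$.
\begin{itemize}
\item If $\bar\varrho=\|Y\|$, then $\|x-Y\|\leq3\omega_{k-1}$. This has
probability at most $C\lambda(\omega_{k-1}/W)^m$.
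\item If $\bar\varrho=u-V$, then $\|x-(u-V)\hat Y\|\leq3\omega_{k-1}$ and
$\|Y\|\leq u-V$. So $V$ lies in a fixed interval of length $6\omega_{k-1}$, and $Y$
is within $3\omega_{k-1}$ of the segment $[0,x]$. Since $\|Y\|\leq W$, this has
probability at most $C\lambda(\omega_{k-1}/w)(\omega_{k-1}/W)^{m-1}$.
\item If $\bar\varrho=R$, then $\|x-\mu R\hat Y-(1-\mu)P'\|\leq3\omega_k$, where
$\mu=\mu(z)$ is not random. The direction $\hat Y$ has density at most $C\lambda$
on the sphere, so $R\hat Y$ has density at most $C\lambda\rho^{-m}$. We condition on
$P'$ if $\mu\geq\frac12$, and on $R\hat Y$ otherwise. Either way the probability is
at most $C\lambda(\omega_k/\rho)^m$.
\end{itemize}
Each of these bounds is at most $C\lambda\pi_k$, which proves (\ref{tail}).

Now condition on $\calG_\tau$. Each part of $\calR_\tau$ belongs to cell $\tau$, to
the tail of some $B_k$ with $k\geq1$, or to a later sibling of some $B_k$ with
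$k<K$. We bound the contributions of these parts to $(\iota(y)-\tau)_+$
separately. That of cell $\tau$ is at most $1$.

Consider the tail of $B_k$, and let $j=J_k-i_k+1$. This tail accounts for ranks at
most $\tau+jN_{k-1}$. The point $Y$ is $j$ steps of the walk beyond those
revealed, and the exit point of $B_k$ has not been revealed. So (\ref{tail})
applies with $\lambda=CJ_k/j$, and the expected contribution is at most
$CN_k\pi_k$.

Consider finally the $j$-th later sibling $B$ of $B_k$, with everything it
contains. It accounts for ranks at most $\tau+(j+1)N_k$. The slabs of the siblings
are $\calG_\tau$-measurable, so at most two values of $j$ matter for a given $y$.
The entry point $P$ of $B$ is $j$ steps of the parent's walk beyond those revealed.
For $y$ to belong to $B$ we need $\|x-P\|\leq3m\ell_k$, which confines the
corresponding lattice point $Z$ to at most $C$ values. By (\ref{walk}), it takes
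one of them with probability at most $C/j$. For $k=0$, the expected contribution
is thus at most $C$.

For $k\geq1$, condition further on all the steps $\xi$ of the parent. Then $P$ and
$P'$ are independent and uniform on cubes of side $\ell_k$, and the variable $z_1$
of $B$ is independent of them and uniform on an interval of length $\ell_k$. By
part 2 of Lemma~\ref{geom}, the probability that $y$ is in the basin, head or body
of $B$ is at most
\[
C(W_k/\ell_k)^m+C(\rho_k/\ell_k)^m(w_k/\ell_k)\leq C\pi_k .
\]
The same bound holds for the tail of $B$, by (\ref{tail}) with $\lambda=C$. The
expected contribution is therefore at most $(j+1)N_k\,C\pi_k/j\leq CN_k\pi_k$.

Summing over the levels and using (\ref{pi}) and (\ref{sizes}), we obtain the
bound $C+C\sum_kL_k^{-\eta}\leq C$.
\end{proof}

\framed{lemma}{progress}{For every method and every $t\geq1$, the probability that
one of $y_1,\ldots,y_t$ has rank $N$ is at most $Ct/N$.}

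\begin{proof}
We may fix the seed and assume that $t\leq N/2$. Let $s=\lfloor N/(2t)\rfloor$ and
$G=\{1,1+s,1+2s,\ldots\}$. Define a counter by $\tau_1=1$, with $\tau_{i+1}$ the
smallest element of $G$ larger than $\max(\tau_i,\iota(y_i))$. Then
\begin{equation}\label{counter}
0<\tau_{i+1}-\tau_i\leq s+(\iota(y_i)-\tau_i)_+ .
\end{equation}

For $\tau\in G$ with $\tau\leq N$, let $f_\tau$ and $\iota_\tau$ be defined like $f$
and $\iota$, but with $\phi$ set to zero and the valley removed for
$z\geq\zeta_\tau$, and with the basins having $z_B>\zeta_\tau$ omitted. They are
$\calG_\tau$-measurable, and agree with $f$ and $\iota$ on the open set
$\R^n\setminus\calR_\tau$. Run the method and the counter on $f_\tau$ and
$\iota_\tau$, returning zeros wherever $f_\tau$ is not smooth. Let $\bar y_\tau$ be
the point chosen when this counter equals $\tau$, or the origin if it never does.
Then $\bar y_\tau$ is $\calG_\tau$-measurable. If $\tau_i=\tau$ in the true run,
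then $y_1,\ldots,y_{i-1}$ have rank less than $\tau$ and so lie outside
$\calR_\tau$. The two runs then coincide up to step $i$, and $y_i=\bar y_\tau$.

Suppose that one of $y_1,\ldots,y_t$ has rank $N$, so that $\tau_{t+1}>N$. Summing
(\ref{counter}) until the counter first exceeds $N$ gives
\[
N\leq st+\Sigma,\quad\mbox{where}\quad
\Sigma=\sum_{\tau\in G,\ \tau\leq N}(\iota(\bar y_\tau)-\tau)_+ .
\]
Hence $\Sigma\geq N/2$. By Lemma~\ref{hit}, $\mathbb{E}[\Sigma]\leq CN/s$, and
Markov's inequality bounds the probability of this event by $C/s\leq Ct/N$.
\end{proof}

\noindent
A change of scale now gives our main result.

\framed{theorem}{main}{Let $q>1$, $1<\kappa\leq\chi$ and $n>3\kappa$. There is a
constant $C=C(n,q,\kappa)$ with the following property. For every
$\epsilon\in(0,1)$, there is a random $C^\infty$ function on $\R^n$, satisfying
F.$q$, such that for every method and every $t\geq1$,
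\[
\mathbb{P}\big(\mbox{one of $y_1,\ldots,y_t$ is $\epsilon$-critical}\big)
\leq C\,t\,\epsilon^{\kappa}.
\]
In particular, for every method there is a $C^\infty$ function satisfying F.$q$ on
which, with probability at least $2/3$, none of the first
$\lfloor\epsilon^{-\kappa}/(3C)\rfloor$ points is $\epsilon$-critical.}

\begin{proof}
We have $n\geq4$, and $\beta=1-1/\kappa$ lies in $(0,1-3/n)$. Let
$T=c_1\epsilon^{-\kappa}$, with $c_1$ chosen below. If $T<L_*^\theta$, the bound is
trivial for large $C$. Otherwise take $f$ from (\ref{fdef}) and put
\[
f_\epsilon(y)=\frac{f(\lambda y)}{2T},\quad\mbox{where}\quad
\lambda=\frac{4T\epsilon}{c_0}.
\]
By (\ref{gap}), $f_\epsilon(0)-\inf f_\epsilon\leq1$. If $1<q'\leq q$, then
$(q'-1)/q'\leq1/\kappa$, and Lemma~\ref{smooth} gives
\[
[f_\epsilon]_{q'}\leq C\epsilon^{q'}\max\big(T^{q'-1},T^{q'/\kappa}\big)
=C\,c_1^{q'/\kappa}.
\]
Thus F.$q$ holds if $c_1$ is small enough. If $y$ is $\epsilon$-critical for
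$f_\epsilon$, then $\|\nabla f(\lambda y)\|\leq c_0/2$, so $\lambda y$ has rank $N$. A
method applied to $f_\epsilon$ is, after rescaling, a method applied to $f$. The
bound now follows from Lemma~\ref{progress} and $N\geq T/L_*^\theta$. The last
statement follows by averaging over the random function.
\end{proof}

\noindent
The valley of $f_\epsilon$ descends over a distance of order $1/\epsilon$, so there
is no conflict with the faster methods known for the unit cube \cite{Vav,BM}.

\section{Complexity and optimality in fixed dimension}

Let $\mathcal{N}(n,q,\epsilon)$ be the smallest $t$ for which some method, on every
function satisfying F.$q$, produces an $\epsilon$-critical point within $t$
evaluations with probability at least $1/2$.

\subsection{Regularization methods and steepest descent}

On functions satisfying F.$q$ and from the starting point $0$, the following
deterministic methods need at most $C\epsilon^{-\chi}$ evaluations: steepest
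descent for $q=2$ \cite[p.~29]{Nes}, the $(2+\alpha)$-regularization method for
$q=2+\alpha$ with $\alpha\in(0,1]$ \cite[Theorem~4.1]{CGT17}, and regularization of
the Taylor model of degree $p$ for general $q$ \cite{CGT19}. Theorem~\ref{main}
with $\kappa=\chi$ gives the matching lower bound.

\framed{theorem}{opt}{If $n>3\chi$, then
$c\,\epsilon^{-\chi}\leq\mathcal{N}(n,q,\epsilon)\leq C\epsilon^{-\chi}$ for all
$\epsilon\in(0,1)$, and the methods just listed are optimal in order among all
methods. In particular, this holds for cubic regularization when $n\geq5$, for
steepest descent when $n\geq7$, and for every $q>4$ when $n\geq4$.}

\noindent
The case $q=2$ answers the question of \cite{CBS}, with $n=7$ in place of
$n=\calO(\log(1/\epsilon))$. Unlike the example of \cite[Theorem~3.2]{CGT17}, ours
determines the order rather than the exact number of evaluations, and it is not
bounded above. The gap $f(0)-\inf f$, which is the quantity entering the upper
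bounds, is at most $1$.

\subsection{Other second-order methods}

For $\alpha=1$, the lower bound is extended in \cite[Sections~5 and~6]{CGT17} to
part of the class of Curtis, Robinson and Samadi \cite{CRS} and, under conditions
on its parameters, to the method of Royer and Wright \cite{RW}. For $n\geq5$,
Theorem~\ref{main} removes these restrictions. It also covers methods with memory,
extrapolation, sampling or global searches.

\subsection{Lower dimensions}

If $4\leq n\leq3\chi$, Theorem~\ref{main} applies with every $\kappa\in(1,n/3)$, so
that
\[
\mathcal{N}(n,q,\epsilon)\geq\epsilon^{-n/3+o(1)}\quad\mbox{as }\epsilon\to0 .
\]
This improves on the order $\epsilon^{-1}$ in all these dimensions. It also shows
that steepest descent has the optimal exponent when $n=6$.

\section{A faster method in low dimension}

We now show that the condition on $n$ cannot be relaxed to $n\geq3$. Our method
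combines Aldous' sampling technique for discrete local search \cite{Ald} with the
trapping idea of \cite{BM,HZ,ZSS}. Its penalty terms are those of Ekeland's
principle \cite{Eke}.

In this section $x$ and $y$ are points of $\R^n$. After replacing $f(y)$ by
$\epsilon^{-\chi}f(\epsilon^{1/(q-1)}y)$, we seek a $1$-critical point of a function
with $[f]_q\leq1$ and $f(0)-\inf f\leq\epsilon^{-\chi}$. Its Taylor polynomial $T_x$
of degree $p$ at $x$ satisfies
\begin{equation}\label{taylor}
|f(y)-T_x(y)|\leq\|y-x\|^q,\qquad
\|\nabla f(y)-\nabla T_x(y)\|\leq\|y-x\|^{q-1}.
\end{equation}
Put $\Delta_k=2\epsilon^{-\chi}16^{-k\chi}$ and $r_0=8^{-1/(q-1)}$.

The procedure $\mathsf{D}_k(x,\psi,\Omega)$ takes a known function $\psi$ with
Lipschitz constant at most $\frac12(1-2^{-k})$, a known closed set $\Omega$, and a
point $x\in\Omega$ such that $g=f+\psi$ satisfies $g>g(x)$ on $\partial\Omega$. It
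either \emph{stops} the whole computation at a $1$-critical point, or
\emph{returns} a point $y\in\Omega$ with $g(y)\leq g(x)-\Delta_k$.

If $\Delta_k\leq r_0/8$, it follows the steepest-descent curve of $T_x$ from $x$ for
a length $r_0$. It stops at the first point where $\|\nabla T_x\|\leq\frac34$, if
there is one, and otherwise returns the end point.

If $\Delta_k>r_0/8$, define $\delta$ by $4\delta^q=\Delta_{k+1}$, and let
\[
\psi'=\psi+2^{-k-2}\|\cdot-x\|,\qquad g'=f+\psi',\qquad \rho=2^{k+2}\Delta_k .
\]
Tile $\R^n$ by closed cubes of diameter $\delta$. Let $\calQ$ be the set of those
that meet $\Omega$ and are at distance at most $\rho+2\delta$ from $x$. For
$Q\in\calQ$, one evaluation at its centre $x_Q$ gives the minimum $v(Q)$ of
$T_{x_Q}+\psi'$ over $Q\cap\Omega$, and a minimizer $y(Q)$. The procedure continues
as follows.
\begin{description}
\item[Step 1.] Sample $\lceil|\calQ|^{1/2}\rceil$ cubes of $\calQ$ independently and
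uniformly. Let $Q_1$ be one with the least value of $v$, and let $y^1$ be
whichever of $x$ and $y(Q_1)$ has the smaller value of $g'$.
\item[Step 2.] Compute $y^2=\mathsf{D}_{k+1}(y^1,\psi',\Omega)$. If
$\|y^2-x\|\geq\rho$, return $y^2$.
\item[Step 3.] Call $Q\in\calQ$ \emph{low} if $v(Q)\leq g'(y^2)+\delta^q$. Starting
from a cube containing $y^2$, explore the cluster of low cubes, two cubes being
neighbours if they touch. If a cube of the cluster has $\|y(Q)-x\|\geq\rho$, return
$y(Q)$.
\item[Step 4.] Let $\Omega'$ be the part of $\Omega$ covered by the cluster, and $Q_2$
a cube of the cluster with the least value of $v$. Let $y^3$ be whichever of $y^2$
and $y(Q_2)$ has the smaller value of $g'$. Call
$\mathsf{D}_{k+1}(y^3,\psi',\Omega')$.
\end{description}

\framed{theorem}{upper}{Let $n\geq1$, $q>1$ and $\epsilon\in(0,1)$. On every function
satisfying F.$q$, the call $\mathsf{D}_0(0,0,\R^n)$ finds an $\epsilon$-critical
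point after an expected number of at most $C(n,q)\,\epsilon^{-n/2}$ evaluations of
$f$ and its first $p$ derivatives.}

\begin{proof}
We check the specification of $\mathsf{D}_k$ by downward induction on $k$. Let
$\Delta_k\leq r_0/8$. If the procedure stops, then (\ref{taylor}) gives
$\|\nabla f\|\leq\frac34+\frac18$. Otherwise, after a length $s\leq r_0$ along the
curve,
\[
g\leq g(x)-\tfrac34s+\tfrac18s+\tfrac12s=g(x)-\tfrac18s .
\]
So the curve never meets $\partial\Omega$, and its end point is as required.

Now let $\Delta_k>r_0/8$. The Lipschitz constant of $\psi'$ is at most
$\frac12(1-2^{-k-1})$. Also $g'\geq g$ and $g'(x)=g(x)$, so the call in Step~2 is
admissible. Any $y\in\Omega$ with $g'(y)\leq g(x)$ and $\|y-x\|\geq\rho$ satisfies
$g(y)\leq g(x)-\Delta_k$ and may be returned. By (\ref{taylor}),
\begin{equation}\label{cube}
g'\geq v(Q)-\delta^q\ \mbox{ on }Q\cap\Omega,\qquad g'(y(Q))\leq v(Q)+\delta^q .
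\end{equation}
Hence Step~2 produces a point with
\begin{equation}\label{y2}
g'(y^2)\leq\min\big(g(x),\,v(Q_1)+\delta^q\big)-4\delta^q .
\end{equation}
By (\ref{cube}) and (\ref{y2}), the starting cube of Step~3 is low, and every low
cube has $g'(y(Q))\leq g(x)$ and $v(Q)<v(Q_1)$. In particular, the returns in
Steps~2 and~3 are correct.

If Step~4 is reached, every cube that touches the cluster and meets $\Omega$ belongs
to $\calQ$. A point of $\partial\Omega'$ thus lies on $\partial\Omega$ or in a cube of
$\calQ$ that is not low. In both cases $g'>g'(y^2)\geq g'(y^3)$ there, so the call in
Step~4 is admissible. By (\ref{cube}), $g'(y^3)\leq\min_{\Omega'}g'+2\delta^q$. That
call cannot decrease $g'$ by $4\delta^q$ within $\Omega'$, so it stops. This proves
the specification. Since $\Delta_0>f(0)-\inf f$, the initial call stops as well.

The $i$-th cube in order of increasing $v$ can have $v(Q)<v(Q_1)$ only if none of the
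first $i$ was sampled. The expected number of low cubes is therefore at most
\[
\sum_{i=1}^{|\calQ|}\Big(1-\frac{i}{|\calQ|}\Big)^{\lceil|\calQ|^{1/2}\rceil}
\leq|\calQ|^{1/2}.
\]
Step~3 examines at most $3^n$ cubes for each of them. Moreover
$|\calQ|\leq C(1+\rho/\delta)^n\leq C(2^k\Delta_k^{1/\chi})^n$. A call of depth $k$ thus
uses, apart from its own calls, at most $C(2^k\Delta_k^{1/\chi})^{n/2}$ evaluations in
expectation. This also holds at the last depth, where
$\Delta_k>16^{-\chi}r_0/8$. There are at most $2^k$ calls of depth $k$, so the total
is at most
\[
C\sum_{k\geq0}2^k\big(8^{-k}\epsilon^{-1}\big)^{n/2}\leq C\epsilon^{-n/2}.
\]
\end{proof}

\noindent
By Markov's inequality, $\mathcal{N}(n,q,\epsilon)\leq C\epsilon^{-n/2}$, which is of
smaller order than $\epsilon^{-\chi}$ when $n<2\chi$. For example, in three variables
a Lipschitz continuous gradient is enough for the order $\epsilon^{-3/2}$, whereas
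steepest descent and the trapping method of \cite{HZ} both give $\epsilon^{-2}$.

\section{Conclusions}

We have shown that the order $\epsilon^{-\chi}$ of regularization methods cannot be
improved by any method once $n>3\chi$, and that it can be improved when $n<2\chi$.
For $\alpha$-H\"older continuous Hessians, this gives the following picture.
\begin{center}
\begin{tabular}{l|ccc}
 & can be improved & undecided & cannot be improved\\ \hline
$\alpha=0$ & $n\leq3$ & $n=4,5,6$ & $n\geq7$\\
$0<\alpha\leq1/2$ & $n\leq3$ & $n=4,5$ & $n\geq6$\\
$1/2<\alpha<1$ & $n\leq3$ & $n=4$ & $n\geq5$\\
$\alpha=1$ & $n\leq2$ & $n=3,4$ & $n\geq5$
\end{tabular}
\end{center}

We have not determined the exact threshold. For $n\geq4$, the optimal exponent of
$1/\epsilon$ lies between $\min(\chi,n/3)$ and $\min(\chi,n/2)$. It is also open
whether the order $\epsilon^{-\chi}$ is already optimal for $n=3$ among
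\emph{deterministic} methods, to which Theorem~\ref{upper} does not apply. Finally,
we do not know whether Theorem~\ref{main} holds for objectives that are also bounded
above independently of $\epsilon$.

{\small
\begin{thebibliography}{99}
\bibitem{Aar} S. Aaronson. Lower bounds for local search by quantum arguments.
\emph{SIAM J. Comput.}, 35:804--824, 2006.
\bibitem{Ald} D. Aldous. Minimization algorithms and random walk on the $d$-cube.
\emph{Ann. Probab.}, 11:403--413, 1983.
\bibitem{BM} S. Bubeck and D. Mikulincer. How to trap a gradient flow.
\emph{Proc. COLT}, 940--960, 2020.
\bibitem{CDHS} Y. Carmon, J. C. Duchi, O. Hinder and A. Sidford. Lower bounds for
finding stationary points I. \emph{Math. Program.}, 184:71--120, 2020.
arXiv:1710.11606.
\bibitem{CGT11} C. Cartis, N. I. M. Gould and Ph. L. Toint. Adaptive cubic
regularisation methods for unconstrained optimization. Part II.
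\emph{Math. Program.}, 130:295--319, 2011.
\bibitem{CGT17} C. Cartis, N. I. M. Gould and Ph. L. Toint. Worst-case evaluation
complexity and optimality of second-order methods for nonconvex smooth optimization.
arXiv:1709.07180, 2017.
\bibitem{CGT19} C. Cartis, N. I. M. Gould and Ph. L. Toint. Universal regularization
methods: varying the power, the smoothness and the accuracy.
\emph{SIAM J. Optim.}, 29:595--615, 2019.
\bibitem{CBS} S. Chewi, S. Bubeck and A. Salim. On the complexity of finding
stationary points of smooth functions in one dimension. \emph{Proc. ALT}, 2023.
arXiv:2209.07513.
\bibitem{CRS} F. E. Curtis, D. P. Robinson and M. Samadi. An inexact regularized
Newton framework with a worst-case iteration complexity of
$\calO(\epsilon^{-3/2})$ for nonconvex optimization.
\emph{IMA J. Numer. Anal.}, 39, 2019.
\bibitem{Eke} I. Ekeland. On the variational principle.
\emph{J. Math. Anal. Appl.}, 47:324--353, 1974.
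\bibitem{HZ} A. Hollender and M. Zampetakis. The computational complexity of finding
stationary points in non-convex optimization. \emph{Math. Program.}, 213:281--341,
2025.
\bibitem{Kon} A. Kontogiannis et al. The computational complexity of finding
second-order stationary points. \emph{Proc. ICML}, 2024.
\bibitem{Nes} Yu. Nesterov. \emph{Introductory Lectures on Convex Optimization}.
Kluwer, 2004.
\bibitem{NP} Yu. Nesterov and B. T. Polyak. Cubic regularization of Newton method and
its global performance. \emph{Math. Program.}, 108:177--205, 2006.
\bibitem{RW} C. W. Royer and S. J. Wright. Complexity analysis of second-order
line-search algorithms for smooth nonconvex optimization.
\emph{SIAM J. Optim.}, 28:1448--1477, 2018.
\bibitem{Vav} S. A. Vavasis. Black-box complexity of local minimization.
\emph{SIAM J. Optim.}, 3:60--80, 1993.
\bibitem{WS} B. Woodworth and N. Srebro. Lower bound for randomized first order convex
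optimization. arXiv:1709.03594, 2017.
\bibitem{ZSS} H. Zhou, M. Sugiyama and T. Suzuki. Finding stationary points under
higher-order smoothness: trapping algorithms and first-order lower bounds.
arXiv:2610.02791, 2026.
\bibitem{ZS} H. Zhou and T. Suzuki. On the complexity of finding stationary points of
$p$-th order H\"older smooth functions in one dimension. arXiv:2610.16295, 2026.
\end{thebibliography}}

\end{document}
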